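\documentclass{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{oss}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{teo}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^{N-1}}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\Pp}{P_\phi}
\newcommand{\bd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\la}{\mathfrak a}
\newcommand{\lb}{\mathfrak b}
\newcommand{\psum}{\sideset{}{'}\sum}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\fl}{flat}
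\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Unconditional existence of distributional solutions]{Unconditional Existence of Distributional Solutions to Anisotropic and Inhomogeneous Mean Curvature Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded set of finite perimeter in $\R^N$, $N\ge2$, is the initial datum of a distributional solution, in the sense of Luckhaus and Sturzenhecker, of the anisotropic and inhomogeneous mean curvature flow with forcing and mobility. Neither convergence of the energies nor non-fattening is assumed. The reduced boundaries form a unit-density Brakke flow, and the solutions can be selected so that they obey the comparison principle and form an evolution family. They are limits of the minimizing movements scheme with corrections of vanishing total size. For the uncorrected scheme we remove the restriction on the dimension from the known conditional theorem, and we show by an example that its energy hypothesis cannot be dropped.
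\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the existence of weak solutions $t\mapsto E(t)\subseteq\R^N$, $N\ge2$, of the law
\begin{equation}\label{law}
V(x,t)=\psi(x,\nu_{E(t)}(x))\big(-H^\phi_{E(t)}(x)+f(x,t)\big),\qquad x\in\bd E(t).
\end{equation}
Here $V$ is the outer normal velocity, $\psi$ is a mobility, $f$ is a forcing term, and $H^\phi$ is the first variation of
\[
\Pp(E)=\int_{\bd^*E}\phi(x,\nu_E(x))\ud\HH(x).
\]
We are interested in \emph{distributional} (or $BV$) solutions, for which both the velocity and the curvature are those of the reduced boundary $\bd^*E(t)$.

The notion goes back to Luckhaus and Sturzenhecker \cite{LS}. They showed that the limits of the minimizing movements scheme of \cite{ATW,LS}, called flat flows, are distributional solutions provided the time integrals of the perimeters converge. Chambolle, De Gennaro and Morini \cite[Theorem 1.2]{CDM} extended this to \eqref{law}. Besides the convergence of the energies, they need $N\le3$, or $N\le7$ and $\phi$ close to the Euclidean norm. The energy hypothesis forbids sheets of the approximating boundaries to cancel in the limit. It has been verified for mean-convex sets \cite{DL,CN}.

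Later work avoids this hypothesis in one of two ways. The first is to keep the cancelled sheets as part of the solution. This leads to the generalized $BV$ flows of Stuvard and Tonegawa \cite{ST} and to the varifold solutions of Hensel and Laux \cite{HL}. De Gennaro and Stuvard \cite{DS} recently proved that, for the isotropic flow without forcing and $N\le7$, every flat flow is a generalized $BV$ flow. The curvature is then that of a Brakke flow which may have higher multiplicity. The second way is to restrict the initial datum. Almost every level set of the isotropic viscosity solution is a unit-density Brakke flow \cite{ES} and a $BV$ solution \cite{UL}, and Ilmanen \cite{Ilm} treated non-fattening data by restarting the flow. The strongest result in this direction that we know is due to Antonini, De Rosa, Morini and Stuvard \cite{ADMS}. For norms $\phi,\psi$ independent of $x$, with $\phi$ strictly convex and $C^1$, and for $f=0$, they obtain in every dimension a $BV$ solution which is a unit-density Brakke flow, provided the datum does not fatten.

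In the present work we construct such a solution for \emph{every} bounded set of finite perimeter, and for the full equation \eqref{law}. To our knowledge this is new already for the classical mean curvature flow in arbitrary dimension.

As in \cite{Ilm,ADMS}, cancelled sheets are discarded by restarting. For non-fattening data a restart does not change the limit, by uniqueness. In general it may change the whole future of the flow, and a limit of restarted flows may develop new cancellations. We replace uniqueness by order. We first construct a \emph{lowest} limit flow, which can only grow when it is restarted. A maximality argument then gives a flow that is left unchanged by every restart, and for this flow the energies converge.

\subsection{Main results}
Throughout the paper we assume, for some $\lambda\ge1$,
\begin{equation}\tag{H}\label{H}
\begin{aligned}
&\phi,\psi:\R^N\times\R^N\to[0,\infty)\text{ are continuous, and convex and positively $1$-homogeneous in }p;\\
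&\lambda^{-1}|p|\le\phi(x,p),\psi(x,p)\le\lambda|p|,\qquad f\text{ is bounded and continuous};\\
&\phi\text{ is $C^1$ for $p\ne0$},\quad|\nabla_x\phi(x,p)|\le\lambda|p|,\quad\{\phi(x,\cdot)\le1\}\text{ is strictly convex};\\
&\text{either $\phi$ does not depend on $x$, or $\nabla_p\phi$ is Lipschitz on }\R^N\times S^{N-1}.
\end{aligned}
\end{equation}
The anisotropies need not be even. The regular elliptic integrands of \cite{CDM} are included when they are $C^1$ in $x$, a property we need in order to write the first variation. So are the strictly convex $C^1$ norms of \cite{ADMS}.

Let $\X$ be the class of bounded sets of finite perimeter, modulo null sets and with the $L^1$ distance. We write $\mu_E(\zeta)=\int_{\bd^*E}\zeta\,\phi(x,\nu_E)\ud\HH$. In boundary integrals, $\phi,\psi$ and their derivatives are evaluated at $(x,\nu)$, where $\nu$ is the outer normal.

\begin{defin}\label{def:sol}
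Let $E:[s,T]\to\X$ be continuous, with $E(t)$ equibounded and of equibounded perimeter. It is a \emph{distributional solution} of \eqref{law} if there is $v$ with $\int_s^T\int_{\bd^*E(t)}v^2<\infty$ such that:
\begin{itemize}
\item[(1)] for a.e.\ $t$, the function $H:=f-v$ is the weak $\phi$-curvature of $E(t)$, see \eqref{weakH};
\item[(2)] for all $s\le t_1<t_2\le T$ and $\eta\in C^1(\R^N\times\R)$,
\begin{equation}\label{transport}
\Big[\int_{E(t)}\eta\ud x\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\int_{E(t)}\bd_t\eta\ud x\ud t+\int_{t_1}^{t_2}\!\int_{\bd^*E(t)}\psi v\eta\ud\HH\ud t .
\end{equation}
\end{itemize}
It satisfies \emph{Brakke's inequality from $t_1$} if, for all $t_2\in(t_1,T]$ and $0\le\zeta\in C^1(\R^N\times\R)$,
\begin{equation}\label{brakke}
\big[\mu_{E(t)}(\zeta(\cdot,t))\big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\int_{\bd^*E(t)}\Big(\phi\,\bd_t\zeta+\psi v\,\big(\zeta H+\nabla\zeta\cdot\nabla_p\phi\big)\Big)\ud\HH\ud t .
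\end{equation}
\end{defin}
By \eqref{transport}, $v$ is determined by $E$. The choice $\zeta=1$ in \eqref{brakke} gives the optimal dissipation inequality
\[
\Pp(E(t_2))+\int_{t_1}^{t_2}\!\int_{\bd^*E(t)}\psi v^2\le\Pp(E(t_1))+\int_{t_1}^{t_2}\!\int_{\bd^*E(t)}\psi fv ,
\]
whose validity for the scheme was raised as a question in \cite{CDM}.

We now recall the scheme. Let $d_F$ be the signed $\psi$-distance from $F$, see \eqref{sd}. For $h>0$ and $j\ge0$ put $f_j=\fint_{jh}^{(j+1)h}f(\cdot,t)\ud t$. The \emph{incremental problem} at step $j$ with datum $F$ is
\begin{equation}\label{ATW}
\min_E\Big\{\Pp(E)+\int_E\Big(\frac{d_F}h-f_j\Big)\ud x\Big\}.
\end{equation}
A \emph{discrete flow} is a sequence $(E_j)$ in which $E_{j+1}$ solves \eqref{ATW} with $F=E_j$. We put $E^h(t)=E_{[t/h]}$, and call \emph{flat flow} any $L^1$ limit of $E^h$ along a sequence $h\to0$. In an \emph{$\e$-corrected flow} some of the steps are replaced by modifications of total size at most $\e$ (Definition \ref{def:corr}).

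\begin{teo}[Existence of distributional solutions]\label{main}
Assume \eqref{H} and let $T>0$. There are maps $U_{s,t}:\X\to\X$, $0\le s\le t\le T$, with the following properties.
\begin{itemize}
\item[(i)] $U_{s,s}F=F$ and $U_{r,t}U_{s,r}=U_{s,t}$ for $s\le r\le t$.
\item[(ii)] If $F\subseteq F'$, then $U_{s,t}F\subseteq U_{s,t}F'$.
\item[(iii)] For every $s<T$ and $F\in\X$, the curve $E(t)=U_{s,t}F$ is a distributional solution of \eqref{law}. It is $\frac12$-H\"older continuous and satisfies Brakke's inequality from every time.
\item[(iv)] This curve is the uniform $L^1$ limit of $\e_n$-corrected flows $E^n$ with steps $h_n$, where $\e_n,h_n\to0$ and $\int_s^T\Pp(E^n(t))\ud t\to\int_s^T\Pp(E(t))\ud t$.
\end{itemize}
\end{teo}

Composing the maps obtained on consecutive intervals gives solutions for all times. For $\phi=\psi=|\cdot|$ and $f=0$, the measures $\HH\llcorner\bd^*E(t)$ form a unit-density Brakke flow, which is the setting of the partial regularity theory of \cite{Bra,KT}.

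For the scheme without corrections, the restriction on the dimension in \cite[Theorem 1.2]{CDM} is unnecessary.

\begin{teo}[Flat flows in every dimension]\label{cond}
Assume \eqref{H}, and let $E_0\in\X$ with $|\bd E_0|=0$. Let $E$ be the flat flow from $E_0$ obtained along $h_n\to0$, and suppose that
\begin{equation}\label{energy}
\lim_n\int_0^T\Pp(E^{h_n}(t))\ud t=\int_0^T\Pp(E(t))\ud t .
\end{equation}
Then $E$ is a distributional solution with $E(0)=E_0$. It satisfies Brakke's inequality from $0$ and from almost every time.
\end{teo}

The condition $|\bd E_0|=0$ only ensures that the first step does not jump; it is also assumed in \cite{DS}. One would like to delete \eqref{energy} as well. This is impossible, so the corrections in Theorem \ref{main} are needed.

\begin{teo}[A flat flow which is not a solution]\label{counter}
Let $N\ge2$ and $\phi=\psi=|\cdot|$. There are a smooth bounded set $E_0$ and a bounded forcing term $f$, H\"older continuous with every exponent less than $1$, with the following property. The discrete flows from $E_0$ converge on $[0,3]$ as $h\to0$, and for every $t\in[2,3]$ the limit $E(t)$ has no weak curvature in $L^1(\bd^*E(t))$.
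\end{teo}

\section{Preliminaries}
Inclusions between sets are understood up to null sets. A set $E\in\X$ is represented by its points of density one, so that $\bd E$ is the support of $|D\chi_E|$. We put $S_r(E)=\{\dist(\cdot,\bd E)\le r\}$. Unless otherwise stated, the positive constants $c,C$ depend only on $N,\phi,\psi,\|f\|_\infty$, and $h$ is small in terms of the same data.

Let $\psi^\circ(x,\xi)=\sup\{\xi\cdot p:\psi(x,p)\le1\}$, and define $\phi^\circ$ likewise. Let $\dist^\psi(x,y)$ be the infimum of $\int_0^1\psi^\circ(\gamma,\dot\gamma)$ over Lipschitz curves from $x$ to $y$. For $F\ne\emptyset$ set
\begin{equation}\label{sd}
d_F(x)=\inf_{y\in F}\dist^\psi(y,x)-\inf_{y\notin F}\dist^\psi(x,y).
\end{equation}
For $F=\emptyset$ the solution of \eqref{ATW} is $\emptyset$ by convention, and such steps contribute nothing to the estimates below. The function $d_F$ decreases as $F$ increases. Moreover $d_F(y)-d_F(x)\le\dist^\psi(x,y)$, so $d_F$ is $\lambda$-Lipschitz, and
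\begin{equation}\label{eik}
\lambda^{-1}\dist(\cdot,\bd F)\le|d_F|\le\lambda\dist(\cdot,\bd F),\qquad\xi\cdot\nabla d_F(x)\le\psi^\circ(x,\xi)\quad\text{for a.e.\ $x$ and all }\xi .
\end{equation}
If $\psi$ does not depend on $x$, the signed distance from $\{x\cdot\nu<0\}$ is $x\cdot\nu/\psi(\nu)$.

We use freely the basic theory of sets of finite perimeter \cite{Mag}. In particular, $E\mapsto\mu_E(\zeta)$ is lower semicontinuous in $L^1$ for continuous $\zeta\ge0$, and
\begin{equation}\label{submod}
\mu_{E\cap F}+\mu_{E\cup F}\le\mu_E+\mu_F\quad\text{as measures.}
\end{equation}
The size of a correction $E\to F$ will be measured by
\[
\Gamma(E,F)=|E\triangle F|+\sup\big\{\mu_F(\zeta)-\mu_E(\zeta):0\le\zeta\le1,\ \operatorname{Lip}\zeta\le1\big\}.
\]
This quantity is nonnegative and satisfies the triangle inequality. It is not symmetric, since a loss of surface energy is not charged.

\begin{lemma}\label{lem:Gamma}
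For $E,A\in\X$ we have $\Gamma(E,E\cap A)\le\Gamma(E\cup A,A)$. Moreover, the nondecreasing function
\[
\omega_A(\delta):=\sup\{\Gamma(G,A):G\in\X,\ |G\triangle A|\le\delta\}
\]
is finite and tends to $0$ as $\delta\to0$.
\end{lemma}
\begin{proof}
The first claim is \eqref{submod}. Clearly $\omega_A(\delta)\le\delta+\Pp(A)$. If the last claim failed, there would be $G_n\to A$ and admissible $\zeta_n$ with $\mu_A(\zeta_n)-\mu_{G_n}(\zeta_n)\ge c>0$. After multiplication by a cutoff equal to $1$ near $\bar A$, a subsequence of $\zeta_n$ converges uniformly to some $\zeta$ with compact support. For each $\delta>0$ we eventually have $\zeta_n\ge(\zeta-\delta)_+$. This contradicts the lower semicontinuity of $G\mapsto\mu_G((\zeta-\delta)_+)$ when $\delta$ is small.
\end{proof}

\subsection{The first variation of the $\phi$-perimeter}
Let $\Phi_\tau$ be the flow of a smooth compactly supported field $X$, and set
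\[
\dive_\phi X=\nabla_x\phi\cdot X+\phi\dive X-\nu\cdot(\nabla X)\nabla_p\phi .
\]
By the area formula, $\mu_{\Phi_\tau(E)}(\zeta)=\int_{\bd^*E}\zeta(\Phi_\tau)\,\phi(\Phi_\tau,\operatorname{cof}(\nabla\Phi_\tau)\nu)\ud\HH$. Also $\operatorname{cof}\nabla\Phi_\tau=I+\tau(I\dive X-\nabla X^T)+O(\tau^2)$. Hence, for $\zeta\in C^1$ and uniformly in $E$,
\begin{equation}\label{firstvar}
\mu_{\Phi_\tau(E)}(\zeta)-\mu_E(\zeta)=\tau\int_{\bd^*E}\Big(\dive_\phi(\zeta X)+(X\cdot\nu)\nabla\zeta\cdot\nabla_p\phi\Big)\ud\HH+o(\tau)\Pp(E).
\end{equation}
Similarly, for continuous $b$ and with $O(h)$ depending only on $X$,
\begin{equation}\label{volvar}
\int b\,(\chi_{\Phi_h(E)}-\chi_E)\ud x=\int_0^h\!\int_{\bd^*E}b(\Phi_\tau(y))\big(X(y)\cdot\nu(y)+O(h)\big)\ud\HH(y)\ud\tau .
\end{equation}
We call $H\in L^1(\bd^*E)$ the \emph{weak $\phi$-curvature} of $E$ if
\begin{equation}\label{weakH}
\int_{\bd^*E}\dive_\phi X\ud\HH=\int_{\bd^*E}H\,X\cdot\nu\ud\HH\qquad\forall X\in C^1_c(\R^N;\R^N).
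\end{equation}

\begin{oss}
The operator $\dive_\phi$ written in \cite[Section 2.1]{CDM} lacks the term $-\nu\cdot(\nabla X)(\nabla_p\phi-\phi\nu)$. This term vanishes for isotropic $\phi$, but in general it is part of the first variation, and we keep it.
\end{oss}

\section{The minimizing movements approach}
\subsection{The discrete scheme}
Let $g$ be locally bounded, with $g\ge h^{-1/2}$ outside a ball. By the direct method and \eqref{submod}, the functional $\Pp(E)+\int_Eg$ has a smallest minimizer, which increases when $g$ decreases. We denote it by
\[
T_{h,j}F\quad\text{when }g=d_F/h-f_j,\qquad\qquad R_hF\quad\text{when }g=h^{-1/2}(1-2\chi_F).
\]
Thus $R_hF$ minimizes $\Pp(E)+h^{-1/2}|E\triangle F|$. It will serve to regularize the sets from which we restart. Both $T_{h,j}$ and $R_h$ preserve inclusions. The estimates of this subsection are variants of classical ones \cite{ATW,LS,CDM}.

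\begin{lemma}\label{lem:min}
Let $E$ minimize $\Pp(E)+\int_Eg$.
\begin{itemize}
\item[(a)] There is $M_0=M_0(N,\lambda)$ such that, if $g\ge h^{-1/2}$ in $B_{M_0\sqrt h}(x)$, then $E\cap B_{\sqrt h}(x)=\emptyset$. If $g\le-h^{-1/2}$ there, then $B_{\sqrt h}(x)\subseteq E$. In particular $E$ is bounded.
\item[(b)] $\chi_E$ minimizes $\int\phi(x,-Du)+\int gu$ among $u\in BV(\R^N;[0,1])$ with compact support. For $G\in\X$, $0\le\zeta\le1$ and $\operatorname{Lip}\zeta\le1$,
\begin{equation}\label{crude}
\mu_E(\zeta)-\mu_G(\zeta)+\int\zeta g\,(\chi_E-\chi_G)\le\lambda|E\triangle G| .
\end{equation}
\item[(c)] Let $A$ be a bounded Lipschitz open set, and $z$ a Lipschitz field with $\phi^\circ(x,z)\le1$ and $z\cdot\nu_A=\phi(x,\nu_A)$ a.e.\ on $\bd A$. If $\dive z+g>0$ a.e.\ outside $A$, then $E\subseteq A$. If $\dive z+g<0$ a.e.\ in $A$, then $A\subseteq E$.
\end{itemize}
\end{lemma}
\begin{proof}
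(a) Let $m(r)=|E\cap B_r(x)|$. Comparison with $E\setminus B_r(x)$ gives, for a.e.\ $r$,
\begin{equation}\label{ball}
\mu_E(B_r(x))+\int_{E\cap B_r(x)}g\le\lambda m'(r).
\end{equation}
In the first case the isoperimetric inequality yields $m'\ge c(m^{1-1/N}+h^{-1/2}m)$. If $m(\sqrt h)>0$, then $m(2\sqrt h)\ge ch^{N/2}$, and so $m(M_0\sqrt h)\ge ch^{N/2}e^{c(M_0-2)}$. For large $M_0$ this exceeds the volume of the ball. The second case follows by comparison with $E\cup B_r(x)$.

(b) The first claim is the coarea formula. For the second take $u=(1-\zeta)\chi_E+\zeta\chi_G$, for which
\begin{equation}\label{Du}
-Du=-(1-\zeta)D\chi_E-\zeta D\chi_G+(\chi_E-\chi_G)\nabla\zeta\ud x .
\end{equation}

(c) The divergence theorem, \eqref{submod} and minimality give
\[
\int_{E\setminus A}\dive z\le\Pp(E\cup A)-\Pp(A)\le\Pp(E)-\Pp(E\cap A)\le-\int_{E\setminus A}g .
\]
In the same way, $\int_{A\setminus E}(\dive z+g)\ge0$.
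\end{proof}

Let $W=\{\phi^\circ<1\}$ if $\phi$ does not depend on $x$, and $W=B_1$ otherwise. Put $\rad(F)=\inf\{\rho\ge1:F\subseteq\rho W\}$.

\begin{lemma}\label{lem:step}
There are $\sigma,C_0>0$ with the following property. Let $F\in\X$, and let $E$ be either $R_hF$ or a solution of \eqref{ATW}. Then:
\begin{itemize}
\item[(a)] $(E\triangle F)\cup\bd E\subseteq S_{C\sqrt h}(F)$, and for all $x\in\bd E$ and $r\le\sqrt h$,
\begin{equation}\label{dens}
\min\{|E\cap B_r(x)|,|B_r(x)\setminus E|\}\ge\sigma r^N,\qquad\HH(\bd^*E\cap B_r(x))\le\sigma^{-1}r^{N-1};
\end{equation}
\item[(b)] $\Gamma(F,E)\le C|E\triangle F|$, and $\Pp(R_hF)+h^{-1/2}|R_hF\triangle F|\le\Pp(F)$;
\item[(c)] $\rad(E)\le\rad(F)+C_0h$, and $\rad(R_hF)\le\rad(F)$;
\item[(d)] if $E$ solves \eqref{ATW}, then $\int_{\bd^*E}d_F^2\ud\HH\le C\int_{E\triangle F}|d_F|\ud x$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The inclusion follows from Lemma \ref{lem:min}(a) and \eqref{eik}. Hence $|g|\le Ch^{-1/2}$ in $B_{\sqrt h}(x)$ for $x\in\bd E$. Now \eqref{ball} gives the perimeter bound. With the isoperimetric inequality it also gives $m'\ge cm^{1-1/N}$ for $r\le c\sqrt h$, and therefore the first volume bound. The complement is treated in the same way.

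(b) Use \eqref{crude} with $G=F$, noting that $g(\chi_E-\chi_F)\ge-\|f\|_\infty\chi_{E\triangle F}$. For the second claim compare $R_hF$ with $F$.

(c) Let $z(x)=x/\phi^\circ(x)$ if $\phi$ does not depend on $x$, and $z(x)=\nabla_p\phi(x,x/|x|)$ otherwise, cut off near the origin. This field is admissible in Lemma \ref{lem:min}(c) for each $A=\rho W$, $\rho\ge1$, and $|\dive z|\le C$ outside $W$. For \eqref{ATW} we have $g\ge cC_0-\|f\|_\infty$ outside $(\rad(F)+C_0h)W$. For $R_h$ we have $g=h^{-1/2}$ outside $\rad(F)W$. It suffices to take $C_0$ large and $h$ small.

(d) Let $x\in\bd^*E$ with $\rho=|d_F(x)|>0$, so that $\rho\le C\sqrt h$. For small $c$, on $B=B_{c\rho}(x)$ the function $d_F$ has constant sign and $\rho/2\le|d_F|\le2\rho$. By \eqref{dens},
\[
\int_{B\cap\bd^*E}d_F^2\le C\rho^{N+1}\le C\int_{B\cap(E\triangle F)}|d_F| .
\]
We conclude by Besicovitch's covering theorem.
\end{proof}

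A set $E\in\X$ satisfying \eqref{dens} will be called \emph{$h$-regular}. For such a set, the relative isoperimetric inequality and a Vitali covering of $\bd E$ give, for $x\in\bd E$, $r\le\sqrt h$ and $\Lambda\ge1$,
\begin{equation}\label{tube}
\HH(\bd^*E\cap B_r(x))\ge cr^{N-1},\qquad|S_{\Lambda r}(E)|\le C\Lambda^Nr\,\Pp(E).
\end{equation}

\subsection{Corrected flows}
\begin{defin}\label{def:corr}
An \emph{$\e$-corrected flow} on $[s,T]$ with step $h$ consists of $h$-regular sets $E_j$, $[s/h]\le j\le[T/h]$, and of a set $\J$ of indices, such that $E_{j+1}$ solves \eqref{ATW} with datum $E_j$ for $j\notin\J$, and
\[
\sum_{j\in\J}\big(h+\Gamma(E_j,E_{j+1})\big)\le\e .
\]
We identify the flow with the curve $t\mapsto E_{[t/h]}$.
\end{defin}
We write $d_j=d_{E_j}$ and $D_j=\int_{E_{j+1}\triangle E_j}|d_j|$.

\begin{lemma}\label{lem:apriori}
For an $\e$-corrected flow let $j_0=[s/h]$ and $p_0=\Pp(E_{j_0})+\e$. Then, for $i<l$,
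\[
\Pp(E_j)\le e^{C(j-j_0)h}p_0,\qquad\sum_{j\notin\J}\frac{D_j}h\le C_Tp_0,\qquad\sum_{j=i}^{l-1}|E_{j+1}\triangle E_j|\le C_Tp_0\sqrt{(l-i)h}+\e .
\]
\end{lemma}
\begin{proof}
Let $j\notin\J$. By \eqref{eik} and \eqref{tube}, for $r\le\sqrt h$,
\begin{equation}\label{L1}
|(E_{j+1}\triangle E_j)\setminus S_r(E_j)|\le\lambda D_j/r,\qquad|E_{j+1}\triangle E_j|\le Cr\Pp(E_j)+\lambda D_j/r .
\end{equation}
Minimality gives $\Pp(E_{j+1})+D_j/h\le\Pp(E_j)+\|f\|_\infty|E_{j+1}\triangle E_j|$. Taking $r=2\lambda(1+\|f\|_\infty)h$ we get
\[
\Pp(E_{j+1})+\frac{D_j}{2h}\le(1+Ch)\Pp(E_j).
\]
For $j\in\J$ we have $\Pp(E_{j+1})\le\Pp(E_j)+\Gamma(E_j,E_{j+1})$. Iterating and summing proves the first two bounds. For the third, sum \eqref{L1} with $r=\sqrt{h/(l-i)}$.
\end{proof}

\subsection{Limits of corrected flows}
The aim of this subsection is the following statement. Its proof uses no regularity of the minimizers beyond \eqref{dens}, which is why the dimension plays no role.

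\begin{prop}\label{prop:limit}
Let $E^n$ be $\e_n$-corrected flows on $[s,T]$ with steps $h_n$, where $\e_n,h_n\to0$. Assume that they lie in a fixed ball, that $\Pp(E^n(s))$ is bounded, that $E^n(t)\to E(t)$ for all $t$, and that
\[
\int_s^T\Pp(E^n(t))\ud t\to\int_s^T\Pp(E(t))\ud t .
\]
Then $E$ is a distributional solution. It satisfies Brakke's inequality from every $t_1$ such that $\liminf_n\Pp(E^n(t_1))=\Pp(E(t_1))$.
\end{prop}

We work under these hypotheses until the end of the proof, and allow $C$ to depend on $T$ and on the bound for $\Pp(E^n(s))$. We drop the index $n$ from $h_n$ and from the sets $E_j$. For fixed $s\le t_1<t_2\le T$ we abbreviate
\[
\iint_n=\int_{t_1}^{t_2}\!\ud t\int_{\bd^*E^n(t)}\!\ud\HH,\qquad\iint=\int_{t_1}^{t_2}\!\ud t\int_{\bd^*E(t)}\!\ud\HH .
\]
The symbol $\sum'$ denotes the sum over $j\notin\J$ with $[t_1/h]\le j<[t_2/h]$. In its $j$-th term, test functions are evaluated at time $jh$. The omitted steps have total length at most $\e_n$. Hence, for a continuous integrand, both $h\sum'\int_{\bd^*E_j}$ and $h\sum'\int_{\bd^*E_{j+1}}$ differ from $\iint_n$ by $o(1)$.

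Define the discrete velocity by $v^n(\cdot,t)=d_j/h$ if $[t/h]=j+1$ with $j\notin\J$ and $j\ge[s/h]$, and by $v^n(\cdot,t)=0$ otherwise. Lemmas \ref{lem:step}(d) and \ref{lem:apriori} give $\iint_n(v^n)^2\le C$.

\begin{lemma}\label{lem:normals}
Along a subsequence there is $v$, with $\iint v^2\le C$, such that for all $t_1<t_2$ and all continuous $\Psi(x,t,\nu)$,
\[
\iint_n\Psi\to\iint\Psi,\qquad\iint_nv^n\Psi\to\iint v\Psi .
\]
\end{lemma}
\begin{proof}
This is Reshetnyak's argument. Take first $[t_1,t_2]=[s,T]$. The functionals $\Psi\mapsto\iint_n\Psi$ are bounded measures $m_n$ on a compact subset of $\R^N\times[s,T]\times S^{N-1}$. Let $m$ be a weak limit. Disintegrate it into a measure $\rho$ in $(x,t)$ and probabilities $\pi_{x,t}$ on $S^{N-1}$, with barycenters $\bar\nu$. Then $\bar\nu\rho=-D\chi_{E(t)}\ud t$, and the convergence of the energies reads
\[
\int\!\!\int\phi(x,\nu)\ud\pi_{x,t}(\nu)\ud\rho=\int\phi(x,\bar\nu)\ud\rho .
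\]
So equality holds in Jensen's inequality, and by strict convexity $\pi_{x,t}$ is a Dirac mass for $\rho$-a.e.\ $(x,t)$. Thus $m$ is the measure $\Psi\mapsto\iint\Psi$. By the $L^2$ bound, a subsequence of $v^nm_n$ converges to $vm$ with $v\in L^2(m)$. Since $m$ is carried by the graph of the normal, $v$ is a function of $(x,t)$. The uniform bounds on the perimeters and on $v^n$ allow us to restrict to subintervals.
\end{proof}

Next we show that at scale $h$ the distance function is almost affine near most boundary points. For an $h$-regular set $F$, $y\in\bd^*F$ and $K\ge1$, let
\[
\fl_K(y)=\sup_{|z|\le K}\Big|\frac{d_F(y+hz)}h-\frac{\nu_F(y)\cdot z}{\psi(y,\nu_F(y))}\Big|\le2\lambda K .
\]

\begin{lemma}[Flatness]\label{lem:flat}
For every $K\ge1$ we have $\iint_n\fl_K\to0$.
\end{lemma}
\begin{proof}
Put $K'=(\lambda^2+3)K$ and $\osc(y)=h^{1-N}\int_{\bd^*F\cap B_{K'h}(y)}|\nu_F-\nu_F(y)|\ud\HH$.

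\noindent\textbf{Step 1.} We claim that $\fl_K(y_i)\to0$ whenever $F_i$ is $h_i$-regular, $h_i\to0$, the points $y_i\in\bd^*F_i$ are bounded, and $\osc(y_i)\to0$.

Up to subsequences, $y_i\to y_0$, $\nu_{F_i}(y_i)\to\nu_0$, and $\tilde F_i=(F_i-y_i)/h_i$ converges in $L^1(B_{K'})$ to a set $\tilde F$. Since $\osc(y_i)\to0$, the measure $-D\chi_{\tilde F}$ is $\nu_0$ times a nonnegative measure. So $\tilde F$ coincides in $B_{K'}$ with a half-space $\{z\cdot\nu_0<a\}$, and the density estimates at the origin force $a=0$. The density estimates also show that, for every $\delta>0$ and large $i$,
\[
\{z\cdot\nu_0<-\delta\}\subseteq\tilde F_i\subseteq\{z\cdot\nu_0<\delta\}\quad\text{in }B_{K'-\delta}.
\]
For $|z|\le K$ the rescaled signed distance is at most $\lambda K$ in absolute value. It is therefore computed by curves of length at most $(\lambda^2+1)K$, which stay in $\bar B_{K'-1}$. There $\psi^\circ(y_i+h_iz,\cdot)\to\psi^\circ(y_0,\cdot)$ uniformly on unit vectors. Hence the rescaled distances converge uniformly on $\bar B_K$ to $z\cdot\nu_0/\psi(y_0,\nu_0)$, as claimed.

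\noindent\textbf{Step 2.} Let $\mathbf n(x,t)$ be a continuous vector field. The triangle inequality, Fubini's theorem and the perimeter bound in \eqref{dens} give
\[
\iint_n\osc\le C_K\iint_n|\nu-\mathbf n|+o(1).
\]
By Lemma \ref{lem:normals} the right-hand side tends to $C_K\iint|\nu-\mathbf n|$, which can be made arbitrarily small. So $\iint_n\osc\to0$. As $\fl_K$ is bounded, Step 1 concludes the proof.
\end{proof}

\begin{prop}[Error estimate]\label{prop:error}
Let $\eta$ be continuous, and let $\beta\in C^1(\R)$ have bounded derivative and $\beta(0)=0$. Then
\begin{equation}\label{error}
\psum\int(\chi_{E_{j+1}}-\chi_{E_j})\,\eta\,\beta'(d_j/h)\ud x-\iint_n\eta\,\psi\,\beta(v^n)\longrightarrow0 .
\end{equation}
\end{prop}
\begin{proof}
Both terms are bounded by $C\|\beta'\|_\infty\sup|\eta|$, so we may take $\eta$ smooth. In this proof $C$ may depend on $\eta$ and $\beta$. Fix $\delta\in(0,1)$. Since $\psi(x,\nu)=\max\{\xi\cdot\nu:\psi^\circ(x,\xi)\le1\}$, Lusin's theorem and a partition of unity provide a smooth compactly supported field $\xi(x,t)$ with
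\[
\psi^\circ(x,\xi)\le1,\qquad\iint(\psi-\xi\cdot\nu)\le\delta .
\]
By \eqref{eik}, $0\le1-\xi\cdot\nabla d_j\le C$ a.e.

Apply the divergence theorem on $E_{j+1}$ and on $E_j$ to the Lipschitz field $h\beta(d_j/h)\eta\xi$, which vanishes on $\bd E_j$. Subtracting the two identities gives
\begin{multline}\label{divid}
\Big|\int(\chi_{E_{j+1}}-\chi_{E_j})\eta\beta'(d_j/h)-h\int_{\bd^*E_{j+1}}\eta\beta(d_j/h)\,\xi\cdot\nu\Big|\\
\le C\int_{E_{j+1}\triangle E_j}(1-\xi\cdot\nabla d_j)\ud x+C_\xi D_j .
\end{multline}
We know that $\sum'D_j\le Ch$. Let $K=\delta^{-1/2}$ and $r=Kh$. By \eqref{L1}, the part of the last integral outside $S_r(E_j)$ sums to at most $C/K$.

If $x\in S_r(E_j)$, then $\HH(\bd^*E_j\cap B_{2r}(x))\ge cr^{N-1}$. As the integrand is nonnegative, Fubini's theorem gives
\begin{align*}
\int_{S_r(E_j)}(1-\xi\cdot\nabla d_j)&\le Cr^{1-N}\int_{\bd^*E_j}\int_{B_{2r}(y)}(1-\xi\cdot\nabla d_j)\ud x\ud\HH(y)\\
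&\le Cr\int_{\bd^*E_j}\big(\psi-\xi\cdot\nu+\fl_{2K}+C_\xi r\big)\ud\HH .
\end{align*}
For the second inequality we froze $\xi$ at $y$ and wrote $\int_{B_{2r}(y)}\nabla d_j$ as an integral over the sphere. On the sphere, $d_j(x)$ differs from $\nu(y)\cdot(x-y)/\psi(y,\nu(y))$ by at most $h\fl_{2K}(y)$.

By Lemmas \ref{lem:normals} and \ref{lem:flat}, the sum of the right-hand sides of \eqref{divid} has upper limit at most $C/K+CK\delta=2C\sqrt\delta$. Replacing $\xi\cdot\nu$ by $\psi$ on the left costs $C\iint_n|v^n|(\psi-\xi\cdot\nu)\le C\sqrt\delta+o(1)$, by the Cauchy--Schwarz inequality. Now let $\delta\to0$.
\end{proof}

For Brakke's inequality we compare $E_{j+1}$ with a smooth deformation of $E_j$ and then optimize over the deformation, as De Gennaro and Stuvard do in \cite{DS}. They localize the comparison by a calibration; here we use an explicit competitor. Let $\zeta$ be smooth with $0\le\zeta\le1$ and $|\nabla\zeta|\le1$. Let $X,Z$ be smooth compactly supported fields with $|Z|\le\lambda$. Let $G_j$ be the image of $E_j$ under the time-$h$ flow of $X(\cdot,jh)$, and put $g_j=d_j/h-f_j$ and
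\[
Q_j=\mu_{E_{j+1}}(\zeta)-\mu_{G_j}(\zeta)+\int(\chi_{E_{j+1}}-\chi_{G_j})(\zeta g_j-Z\cdot\nabla\zeta)\ud x .
\]

\begin{lemma}[Localized minimality]\label{lem:local}
For every $K\ge1+\|X\|_\infty$, with $C$ independent of $K$ and $Z$,
\[
\limsup_n\psum Q_j\le\frac CK+CK\iint|\nabla_p\phi-Z| .
\]
\end{lemma}
\begin{proof}
Fix $M\ge1$ and set $r=Kh$, $\theta=Mh$. Write $F,F',G,g$ for $E_j,E_{j+1},G_j,g_j$, and $S=S_r(F)$. Let $\varrho\ge0$ be a mollifier supported in $B_3$ and positive on $\bar B_2$, and let $\varrho_r=r^{-N}\varrho(\cdot/r)$. We test the minimality of $F'$, in the form of Lemma \ref{lem:min}(b), with
\[
u=(1-\theta)\big[(1-\zeta)\chi_{F'}+\zeta\chi_G\big]+\theta w,\qquad w=\varrho_r*\chi_F .
\]
The last term adds a large, almost normal gradient on $S$, around which $\phi$ can be linearized.

Put $p=(1-\theta)(\chi_{F'}-\chi_G)\nabla\zeta$. By \eqref{Du},
\[
\int\phi(x,-Du)\le(1-\theta)\big[\Pp(F')-\mu_{F'}(\zeta)+\mu_G(\zeta)\big]+\int\phi(x,p-\theta\nabla w)\ud x .
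\]
Let $m_x=\varrho_r(x-\cdot)\HH\llcorner\bd^*F$, with total mass $a(x)$. Then $-\nabla w(x)=\int\nu\ud m_x$, and $a\ge c/r$ on $S$ by \eqref{tube}. Choose a nondecreasing modulus $\varpi$ such that
\[
\phi(x,\nu+q)\le\phi(x,\nu)+\nabla_p\phi(x,\nu)\cdot q+|q|\varpi(|q|)
\]
for $|\nu|=1$, all $q$, and $x$ in a large fixed ball. For $x\in S$ we have $|p|/(\theta a)\le CK/M$, so Jensen's inequality gives
\begin{align*}
\phi(x,p-\theta\nabla w)&\le\int\phi(x,\theta\nu+p/a)\ud m_x\\
&\le\theta\int\phi(x,\nu)\ud m_x+Z\cdot p+Cr\int|\nabla_p\phi(x,\nu)-Z(x)|\ud m_x+|p|\,\varpi(CK/M).
\end{align*}
For $x\notin S$ we simply use $\phi(x,p-\theta\nabla w)\le\theta\int\phi(x,\nu)\ud m_x+Z\cdot p+2\lambda|p|$. Moreover, $\int\!\int\phi(x,\nu)\ud m_x\ud x\le(1+Cr)\Pp(F)$.

As for the volume term,
\[
\int g(u-\chi_{F'})=-(1-\theta)\int\zeta g(\chi_{F'}-\chi_G)+\theta\int g(w-\chi_F)+\theta\int g(\chi_F-\chi_{F'}).
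\]
The function $w-\chi_F$ is supported in $S_{3r}(F)$, where $|g|\le CK$, and has $L^1$ norm at most $Cr$. The last integral is at most $\|f\|_\infty|F\triangle F'|$. Inserting all this in $\Pp(F')\le\int\phi(x,-Du)+\int g(u-\chi_{F'})$, we obtain
\begin{align*}
(1-\theta)Q_j\le{}&\theta\big(\Pp(F)-\Pp(F')+CK^2h+C|F\triangle F'|\big)+2\lambda|(F'\triangle G)\setminus S|\\
&+\varpi(CK/M)|F'\triangle G|+Cr\int_{\bd^*F}\big(|\nabla_p\phi-Z|+o(1)\big)\ud\HH ,
\end{align*}
where $o(1)$ is uniform in $j$.

We sum over $j$. Corrections raise the perimeter by at most $\e_n$ in total, so $\sum'(\Pp(E_j)-\Pp(E_{j+1}))\le C$, and the terms carrying the factor $\theta$ sum to $o(1)$. Since $G\triangle F\subseteq S$, the next terms sum to at most $C/K$ by \eqref{L1}. Finally $\sum'|E_{j+1}\triangle G_j|\le C_X$ by Lemma \ref{lem:apriori} and \eqref{tube}. Let $n\to\infty$ and then $M\to\infty$.
\end{proof}

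\begin{proof}[Proof of Proposition \ref{prop:limit}]
By Lemma \ref{lem:apriori}, $E$ is continuous and has bounded perimeters.

\noindent\textbf{Step 1: the two equations.} For $j\notin\J$, the Euler--Lagrange equation of \eqref{ATW} is
\[
\int_{\bd^*E_{j+1}}\dive_\phi X=\int_{\bd^*E_{j+1}}(f_j-d_j/h)\,X\cdot\nu .
\]
Multiply by $h$, sum, and use Lemma \ref{lem:normals}. This gives $\iint\dive_\phi X=\iint(f-v)X\cdot\nu$ for all $t_1<t_2$. Letting $X$ vary in a countable dense family proves Definition \ref{def:sol}(1). Proposition \ref{prop:error} with $\beta(a)=a$ gives
\begin{equation}\label{vel}
\psum\int(\chi_{E_{j+1}}-\chi_{E_j})\eta\to\iint\psi v\eta\qquad\text{for continuous }\eta .
\end{equation}
Including the indices $j\in\J$ changes the sum by at most $\e_n\sup|\eta|$. Summation by parts then yields \eqref{transport}. In particular $v$ does not depend on the subsequence.

\noindent\textbf{Step 2: the two quadratic terms.} Let $\zeta,X,Z$ be as in Lemma \ref{lem:local}. We claim that
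\begin{gather}
\liminf_n\psum\int(\chi_{E_{j+1}}-\chi_{E_j})\zeta\frac{d_j}h\ge\frac12\iint\zeta\psi v^2,\label{q1}\\
\lim_n\psum\int(\chi_{G_j}-\chi_{E_j})\zeta\frac{d_j}h=\frac12\iint\zeta\frac{(X\cdot\nu)^2}\psi .\label{q2}
\end{gather}
For \eqref{q1}, take a bounded continuous function $b(x,t)$. Let $\beta(0)=0$, and let $\beta'$ be the identity truncated at $\pm\|b\|_\infty$. Then
\[
(\chi_{E_{j+1}}-\chi_{E_j})\frac{d_j}h\ge(\chi_{E_{j+1}}-\chi_{E_j})\beta'\Big(\frac{d_j}h\Big),\qquad\beta(v^n)\ge bv^n-\frac{b^2}2 ,
\]
the latter by convexity. By \eqref{error}, the lower limit in \eqref{q1} is at least $\iint\zeta\psi(bv-b^2/2)$. Now let $b\to v$ in $L^2$.

For \eqref{q2}, use \eqref{volvar}. For $y\in\bd^*E_j$, $0\le\tau\le h$ and $K\ge1+\|X\|_\infty$,
\[
\Big|\frac{d_j(\Phi_\tau(y))}h-\frac\tau h\,\frac{X\cdot\nu}\psi\Big|\le\fl_K(y)+C_Xh ,
\]
so Lemmas \ref{lem:normals} and \ref{lem:flat} give the claim.

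\noindent\textbf{Step 3: Brakke's inequality.} By scaling and approximation it suffices to consider $\zeta$ as above. Pass to a subsequence with $\Pp(E^n(t_1))\to\Pp(E(t_1))$. Lower semicontinuity, applied to $\zeta$ and to $1-\zeta$, gives $\mu_{E^n(t_1)}(\zeta)\to\mu_{E(t_1)}(\zeta)$. At $t_2$ lower semicontinuity suffices. The corrections raise $\mu_{E_j}(\zeta)$ by at most $\e_n$ in total. Therefore
\[
\big[\mu_{E(t)}(\zeta)\big]_{t_1}^{t_2}\le\iint\phi\,\bd_t\zeta+\limsup_n\psum\big(\mu_{E_{j+1}}(\zeta)-\mu_{E_j}(\zeta)\big).
\]
The $j$-th term of the last sum equals
\[
Q_j+\big(\mu_{G_j}(\zeta)-\mu_{E_j}(\zeta)\big)+\int\big[(\chi_{G_j}-\chi_{E_j})-(\chi_{E_{j+1}}-\chi_{E_j})\big](\zeta g_j-Z\cdot\nabla\zeta).
\]
By \eqref{firstvar} and Step 1, the middle terms sum in the limit to $\iint(X\cdot\nu)(\zeta H+\nabla\zeta\cdot\nabla_p\phi)$. By \eqref{volvar} and \eqref{vel}--\eqref{q2}, the sum of the last terms has upper limit at most
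\[
\iint\Big(\zeta\frac{(X\cdot\nu)^2}{2\psi}-\frac12\zeta\psi v^2+(\psi v-X\cdot\nu)(\zeta f+Z\cdot\nabla\zeta)\Big).
\]
Apply Lemma \ref{lem:local}, let $Z\to\nabla_p\phi(x,\nu)$ in $L^2$, and then let $K\to\infty$. Using $H=f-v$, we arrive at
\[
\big[\mu_{E(t)}(\zeta)\big]_{t_1}^{t_2}\le\iint\Big(\phi\,\bd_t\zeta+\psi v(\zeta H+\nabla\zeta\cdot\nabla_p\phi)+\frac\zeta{2\psi}(X\cdot\nu-\psi v)^2\Big).
\]
Letting $X\to\psi v\nu$ in $L^2$ proves \eqref{brakke}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
Since $|\bd E_0|=0$, Lemma \ref{lem:step}(a),(b) shows that the first iterate $E_1$ satisfies $\Gamma(E_0,E_1)\to0$. Hence $E_1\to E_0$ and $\Pp(E_1)\to\Pp(E_0)$. Replacing $E_0$ by $E_1$ and taking $\J=\{0\}$ turns the discrete flow into an $h$-corrected flow. It lies in a fixed ball by Lemma \ref{lem:step}(c). By Lemma \ref{lem:apriori}, it converges at all times to the continuous representative of $E$. Fatou's lemma and \eqref{energy} give $\liminf_n\Pp(E^{h_n}(t))=\Pp(E(t))$ for a.e.\ $t$. Proposition \ref{prop:limit} applies.
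\end{proof}

\section{Selection of an evolution family}
Different flows can only be compared when they have the same step, so we need to take all limits along the same values of $h$. We fix a free ultrafilter $\mathcal U$ on $\mathbb N$. A property holds \emph{for most $h$} if it holds for $h=1/k$ with $k$ in a set belonging to $\mathcal U$. Finitely many such properties hold simultaneously for most $h$, hence for arbitrarily small $h$. Every family in a compact metric space has a limit along $\mathcal U$, denoted by $\lim_{\mathcal U}$. Curves in $\X$ are ordered by inclusion at every time, and carry the uniform $L^1$ distance.

\subsection{Approximable curves}
\begin{defin}\label{def:G}
For $s\in[0,T]$ and $F\in\X$, let $\G(s,F)$ be the set of curves $E:[s,T]\to\X$ with the following property. For every $\e>0$ and for most $h$ there is an $\e$-corrected flow $(E_j)$ on $[s,T]$ with step $h$ such that
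\[
E_{[s/h]}=R_hF,\qquad\rad(E_j)\le\rad(F)+C_0(jh-s)+\e,\qquad\sup_t|E_{[t/h]}\triangle E(t)|\le\e .
\]
\end{defin}
By Lemmas \ref{lem:step} and \ref{lem:apriori}, every $E\in\G(s,F)$ satisfies $E(s)=F$ and
\begin{equation}\label{Gbounds}
\begin{gathered}
\Pp(E(t))\le e^{C(t-s)}\Pp(F),\qquad\rad(E(t))\le\rad(F)+C_0(t-s),\\
|E(t)\triangle E(t')|\le C_T\Pp(F)|t-t'|^{1/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:G}
The set $\G(s,F)$ is compact. If $E\in\G(s,F)$, $s<r<T$ and $E'\in\G(r,E(r))$, then the curve equal to $E$ on $[s,r]$ and to $E'$ on $[r,T]$ belongs to $\G(s,F)$.
\end{lemma}
\begin{proof}
The set is closed by its definition, hence compact by \eqref{Gbounds} and the Arzel\`a--Ascoli theorem. For the second claim take $\e$-corrected flows approximating $E$ and $E'$. Use the first for $j<j_1:=[r/h]$ and the second for $j\ge j_1$. This creates one new correction, of size
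\[
h+\Gamma(E_{j_1-1},R_hE(r))\le h+\omega_{E(r)}\big(\e+|E(r-h)\triangle E(r)|\big)+C\sqrt h\,\Pp(E(r)).
\]
By Lemma \ref{lem:Gamma} this is as small as we like for small $\e$ and $h$. The other requirements follow from \eqref{Gbounds}.
\end{proof}

The restriction of $E\in\G(s,F)$ to $[r,T]$ need not belong to $\G(r,E(r))$, because the approximating flows may carry cancelling sheets at time $r$. We look for curves for which it always does.

\subsection{The lowest flow}
\begin{defin}
A family of maps $U_{s,t}:\X\to\X$, $0\le s\le t\le T$, is \emph{admissible} if:
\begin{itemize}
\item[(A1)] the curve $t\mapsto U_{s,t}F$ belongs to $\G(s,F)$ for all $s$ and $F$;
\item[(A2)] each $U_{s,t}$ preserves inclusions;
\item[(A3)] $U_{s,t}F\subseteq U_{r,t}U_{s,r}F$ for all $s\le r\le t$ and all $F$.
\end{itemize}
\end{defin}

\begin{prop}\label{prop:lowest}
There exists an admissible family.
\end{prop}
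\begin{proof}
We put $L_{T,T}F=F$, and define $L_{s,t}F$ for $s<T$ as the lowest limit of flows which are cut by obstacles at a vanishing cost.

\noindent\textbf{Step 1: flows with obstacles.} Fix $s$ and $F$. A \emph{list} $\la$ is a finite set of pairs $(t_i,A_i)\in(s,T)\times\X$. Define
\[
E_{[s/h]}=R_hF,\qquad E_{j+1}=T_{h,j}\Big(E_j\cap\bigcap_{i:\,[t_i/h]=j}R_hA_i\Big).
\]
These sets are $h$-regular, and $\rad(E_j)\le\rad(F)+C_0(j-[s/h])h$.

Consider an index $j$ at which obstacles act, and let $\hat E$ be the argument of $T_{h,j}$. Then $\Pp(\hat E)\le\Pp(E_j)+\sum_i\Pp(A_i)$, and $\bd\hat E\subseteq\bd E_j\cup\bigcup_i\bd R_hA_i$. By Lemma \ref{lem:step}(a),(b) and \eqref{tube},
\begin{equation}\label{jump}
\Gamma(\hat E,E_{j+1})\le C|S_{C\sqrt h}(\hat E)|\le C\sqrt h\Big(\Pp(E_j)+\sum_i\Pp(A_i)\Big).
\end{equation}
Together with Lemma \ref{lem:apriori} between consecutive obstacles, this bounds the perimeters uniformly in $h$ and $j$. We may therefore define
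\[
E^\la(t)=\lim_{\mathcal U}E_{[t/h]},\qquad\cost(\la)=\sum_i\omega_{A_i}\big(|E^\la(t_i)\setminus A_i|\big).
\]
The set $E^\la(t)$ depends only on the obstacles with $t_i<t$. By the monotonicity of $T_{h,j}$, $R_h$ and $\omega_A$, we have:
\begin{equation}\label{mono}
\parbox{0.85\textwidth}{\emph{Enlarging the list, or replacing $F$ by a subset, makes $E^\la$ smaller and does not increase the contribution of any of the original obstacles to the cost.}}
\end{equation}

We claim that, if $\e>\cost(\la)$, then for most $h$ the flow $(E_j)$ is $\e$-corrected, with $\J=\{[t_i/h]\}$. Perform the intersections one at a time. Each is of the form $F_h\to F_h\cap R_hA_i$, where $F_*:=\lim_{\mathcal U}F_h\subseteq E^\la(t_i)$. By Lemma \ref{lem:Gamma} and the triangle inequality,
\[
\Gamma(F_h,F_h\cap R_hA_i)\le\Gamma(F_h\cup R_hA_i,F_*\cup A_i)+\Gamma(F_*\cup A_i,A_i)+\Gamma(A_i,R_hA_i).
\]
The first and third terms tend to $0$ along $\mathcal U$, by Lemmas \ref{lem:Gamma} and \ref{lem:step}(b). The second is at most $\omega_{A_i}(|E^\la(t_i)\setminus A_i|)$. With \eqref{jump}, this proves the claim.

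\noindent\textbf{Step 2: the lowest limit.} By the claim and Lemma \ref{lem:apriori}, if $\cost(\la)\le1$, then
\[
\Pp(E^\la(t))\le C_F,\qquad|E^\la(t)\triangle E^\la(t')|\le C_F|t-t'|^{1/2}+\cost(\la),
\]
where $C_F$ depends on $F$ and $T$ but not on $\la$. Hence, whenever $\cost(\la_n)\to0$, a subsequence of $E^{\la_n}$ converges uniformly to a continuous curve. Let $\mathcal L(s,F)$ be the set of all such limits. It is nonempty, since the empty list has cost zero, and it is closed by a diagonal argument.

Moreover $\mathcal L(s,F)\subseteq\G(s,F)$. Indeed, let $E^{\la_n}\to E$, and fix a large $n$ and a fine finite grid of times. For most $h$, the discrete flow with list $\la_n$ has small corrections and is close to $E$ on the grid. By Lemma \ref{lem:apriori} it is then uniformly close to $E$. In particular $\mathcal L(s,F)$ is compact.

Let $t\mapsto L_{s,t}F$ minimize $\int_s^T|E(t)|\ud t$ in $\mathcal L(s,F)$, and let $\la_n$ be lists producing it. Take any $E\in\mathcal L(s,F)$, produced by lists $\lb_n$. By \eqref{mono},
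\[
\cost(\la_n\cup\lb_n)\le\cost(\la_n)+\cost(\lb_n)\to0 ,
\]
and these lists produce an element of $\mathcal L(s,F)$ lying below both curves. By minimality and continuity this element is $L_{s,\cdot}F$. Thus
\begin{equation}\label{least}
L_{s,t}F\subseteq E(t)\qquad\text{for all }E\in\mathcal L(s,F)\text{ and all }t .
\end{equation}

\noindent\textbf{Step 3: admissibility.} Property (A1) has been proved. Let $F\subseteq F'$, and apply to $F$ the lists which produce $L_{s,\cdot}F'$. By \eqref{mono} we obtain an element of $\mathcal L(s,F)$ below $L_{s,\cdot}F'$. So \eqref{least} gives (A2).

For (A3) we may assume $s<r<t$. Put $F'=L_{s,r}F$. Let $\la_n$ produce $L_{s,\cdot}F$, and let $\lb_n$, with times in $(r,T)$, produce $L_{r,\cdot}F'$ from the datum $(r,F')$. For the datum $(s,F)$ consider
\[
\mathfrak c_n=\{(t_i,A_i)\in\la_n:t_i<r\}\cup\{(r,F')\}\cup\lb_n .
\]
Up to time $r$ we have $E^{\mathfrak c_n}=E^{\la_n}$. At the index $[r/h]$ the discrete flow is intersected with $R_hF'$, which is the starting set of the flow with datum $(r,F')$. Hence $E^{\mathfrak c_n}\subseteq E^{\lb_n}$ at all times after $r$, and
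\[
\cost(\mathfrak c_n)\le\cost(\la_n)+\omega_{F'}\big(|E^{\la_n}(r)\setminus F'|\big)+\cost(\lb_n)\longrightarrow0 ,
\]
because $E^{\la_n}(r)\to F'$. So the lists $\mathfrak c_n$ produce some $E\in\mathcal L(s,F)$ with $E(t)\subseteq L_{r,t}F'$. Now \eqref{least} gives (A3).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By (A3), restarting an admissible family can only enlarge it. A maximal family is therefore invariant under restarts. This is a fixed point argument of Knaster--Tarski type \cite{Tar}.

\begin{prop}\label{prop:max}
There is an admissible family with $U_{s,t}=U_{r,t}U_{s,r}$ for all $s\le r\le t$.
\end{prop}
\begin{proof}
Order the admissible families by inclusion for all $s,t,F$, and let $(U^\alpha)$ be a nonempty chain. For fixed $s,F$, the curves $U^\alpha_{s,\cdot}F$ form a totally ordered subset of the compact set $\G(s,F)$. Choose an increasing sequence among them along which $\int_s^T|U^\alpha_{s,t}F|\ud t$ tends to its supremum. Its limit $U_{s,\cdot}F$ belongs to $\G(s,F)$ and is the supremum of the chain. The family $U$ satisfies (A1) and (A2). It also satisfies (A3), since for each $\alpha$
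\[
U^\alpha_{s,t}F\subseteq U^\alpha_{r,t}U^\alpha_{s,r}F\subseteq U_{r,t}U^\alpha_{s,r}F\subseteq U_{r,t}U_{s,r}F .
\]
By Proposition \ref{prop:lowest} and Zorn's lemma, there is a maximal admissible family, which we again call $U$.

Fix $r$, and define $U'_{s,t}=U_{r,t}U_{s,r}$ if $s<r<t$ and $U'_{s,t}=U_{s,t}$ otherwise. Then $U'\supseteq U$ by (A3). The family $U'$ satisfies (A2), and (A1) by Lemma \ref{lem:G}. We check (A3) at an intermediate time $q\in(s,t)$. This is immediate if $r\notin(s,t)$ or $q=r$. In the remaining cases, (A2) and (A3) for $U$ give
\begin{align*}
U'_{s,t}F&=U_{r,t}U_{s,r}F\subseteq U_{r,t}U_{q,r}U_{s,q}F=U'_{q,t}U'_{s,q}F&&\text{if }s<q<r<t,\\
U'_{s,t}F&=U_{r,t}U_{s,r}F\subseteq U_{q,t}U_{r,q}U_{s,r}F=U'_{q,t}U'_{s,q}F&&\text{if }s<r<q<t .
\end{align*}
So $U'$ is admissible, and $U'=U$ by maximality. As $r$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
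Let $U$ be given by Proposition \ref{prop:max}. Then (i) and (ii) hold. Let $E(t)=U_{s,t}F$, which is $\frac12$-H\"older continuous by \eqref{Gbounds}. By (i),
\[
E|_{[r,T]}\in\G(r,E(r))\qquad\text{for every }r\in[s,T].
\]
In particular $e^{-Ct}\Pp(E(t))$ is nonincreasing by \eqref{Gbounds}, and $\Pp(E(\cdot))$ is Riemann integrable.

Fix $n$ and let $r_i=s+i(T-s)/n$. For $0\le i<n$, take $\e$-corrected flows with a common step $h$ which start from $R_hE(r_i)$ and approximate $E|_{[r_i,T]}$ as in Definition \ref{def:G}. Join them at the indices $[r_i/h]$, as in the proof of Lemma \ref{lem:G}. For small $\e$ and $h$ we obtain a $\frac1n$-corrected flow $E^n$ with step $h_n\le1/n^2$, at uniform distance at most $1/n$ from $E$, and lying in a ball independent of $n$.

By Lemmas \ref{lem:step}(b) and \ref{lem:apriori}, on the $i$-th piece
\[
\Pp(E^n(t))\le e^{C_T/n}\big(\Pp(E(r_i))+1/n\big).
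\]
The convergence of the Riemann sums gives $\limsup_n\int_s^T\Pp(E^n(t))\ud t\le\int_s^T\Pp(E(t))\ud t$. The opposite inequality for the lower limit follows from Fatou's lemma. This proves (iv).

Since $E^n(s)=R_{h_n}F$, we also have $\Pp(E^n(s))\to\Pp(F)$. By Proposition \ref{prop:limit}, $E$ is a distributional solution and satisfies Brakke's inequality from $s$. The same argument applies to the datum $(t_1,E(t_1))$. By (i) it concerns the same curve, hence the same $v$, and it gives Brakke's inequality from $t_1$. This proves (iii).
\end{proof}

\section{A flat flow which is not a distributional solution}
We let a thin layer close exactly at a given time, and arrange that the discretization error keeps it open with width much larger than $\sqrt h$. The layer is invisible in the limit, but it holds a cusp in place.

\begin{proof}[Proof of Theorem \ref{counter}]
\textbf{Step 1: the data.} Write $x=(x',x_N)$. Choose $b\in C^0([0,3])\cap C^\infty([0,3))$ with $b=0$ on $[0,1]$, $b>0$ on $(1,3)$, and $b(r)=\sqrt{1-(r-2)^2}$ on $[2,3]$. Set
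\[
Q=\{|x'|\le3,\ |x_N|\le b(|x'|)\},\qquad d=\dist(\cdot,Q),\qquad A_w=\{d<w\}.
\]
Thus $Q$ is a flat disc with a thick rim, or a dumbbell if $N=2$.

In $\{x_N\ge0\}\setminus Q$ and close to $Q$, the function $d$ is the distance from a smooth hypersurface, namely the upper sheet of $\bd Q$ continued past $|x'|=3$. Also, $d$ is even in $x_N$. Hence there is $r_0\in(0,1)$ such that $d$ is smooth in $\{0<d<r_0\}$, this region is foliated by normal segments of length $r_0$, and $\Delta d$ agrees there with a bounded Lipschitz function $\kappa$ on $\R^N$. For $0<w<r_0$ the set $A_w$ is smooth, and
\[
d_{A_w}=d-w\quad\text{outside }Q,\qquad d_{A_w}\le-w\quad\text{on }Q .
\]

Choose a smooth $a:[0,\infty)\to[0,r_0/4]$ with $a(0)>0$, with $a'$ equal to a constant $c_*>0$ on $[0,1]$, and with $a=0$ on $[2,\infty)$. Let $\gamma(y)=6y\log(1/y)$ for $0<y\le1/e$, extended by $0$ for $y\le0$ and by $6/e$ for $y\ge1/e$. This function is nondecreasing. We take
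\[
E_0=A_{a(0)},\qquad f(x,t)=\kappa(x)+a'(t)+\gamma\big(d(x)-a(t)\big).
\]
The function $f$ has the required regularity.

\noindent\textbf{Step 2: two recursions.} Put $a_j=a(jh)$ and $C_1=\|\gamma\|_\infty+\|a'\|_\infty$. Let $y_0=\bar y_0=0$ and
\[
y_{j+1}=y_j+\int_{jh}^{(j+1)h}\gamma\big(y_j+a_{j+1}-a(t)\big)\ud t,\qquad\bar y_{j+1}=\bar y_j+h\gamma(\bar y_j+C_1h).
\]
Both sequences are nondecreasing, and $y_j\le\bar y_j$. Comparison with the solution of $u'=\gamma(u)$, $u(0)=C_1h$, gives $\bar y_j\le(C_1h)^{e^{-18}}$ for $jh\le3$. This bound tends to $0$ with $h$.

On the other hand, $y_1\ge3c_*h^2\ge h^3$ for small $h$. So $\ell_j=\log(1/y_j)$ satisfies $\ell_j\le3\log(1/h)$ for $j\ge1$, and $6h\ell_j\le1$. For $j\ge1$ and $(j+1)h\le1$ we have $y_{j+1}\ge y_j(1+6h\ell_j)$, hence $\ell_{j+1}\le(1-3h)\ell_j$. Since $3e^{-3}<1/4$, it follows that $y_j\ge h^{1/4}$ for $j\ge[1/h]$. For smaller $j$ we have $a_j\ge a(0)$. Altogether, for small $h$,
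\begin{equation}\label{widths}
h^{1/4}\le a_j+y_j\le a_j+\bar y_j\le r_0/3\qquad\text{for }jh\le3 .
\end{equation}

\noindent\textbf{Step 3: barriers.} We show by induction that every discrete flow from $E_0$ satisfies
\begin{equation}\label{sandwich}
A_{a_j+y_j}\subseteq E_j\subseteq A_{a_j+\bar y_j}\qquad\text{for }jh\le3 .
\end{equation}
Let $y$ be $y_j$ or $\bar y_j$, and put $w=a_j+y$ and $g=d_{A_w}/h-f_j$. Take $z=\vartheta(d)\nabla d$, where $\vartheta$ is a smooth cutoff with values in $[0,1]$. We require $\vartheta=1$ on $[w/2,r_0/2]$, $\vartheta=0$ near $0$ and beyond $3r_0/4$, $|\vartheta'|\le4/w$ on $[0,w/2]$, and $|\vartheta'|\le8/r_0$ elsewhere. With $C$ depending on the data of Step 1, \eqref{widths} gives for small $h$
\[
\dive z+g\le\frac4w+C-\frac w{2h}<0\quad\text{in }\{d<w/2\},\qquad\dive z+g\ge\frac{r_0}{6h}-C>0\quad\text{in }\{d>r_0/2\}.
\]
In the remaining region $\dive z=\kappa$. There, with $Y=d-a_{j+1}$,
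\[
h(\dive z+g)=Y-y-\int_{jh}^{(j+1)h}\gamma\big(Y+a_{j+1}-a(t)\big)\ud t .
\]
If $y=y_j$, this is negative for $Y<y_{j+1}$. For $Y<y_j$ this is because $\gamma\ge0$, and for $Y\ge y_j$ because $\gamma$ is monotone. If $y=\bar y_j$, it is positive for $Y>\bar y_{j+1}$. This is clear for $Y>\bar y_j+h\|\gamma\|_\infty$, and otherwise the integral is at most $h\gamma(\bar y_j+C_1h)$.

The new widths are $w+O(h)$, so $z$ is the outer normal on the boundary of the corresponding sets. By the inductive hypothesis, $d_{E_j}/h-f_j$ lies below the first choice of $g$ and above the second. Lemma \ref{lem:min}(c) now gives \eqref{sandwich} for $j+1$.

\noindent\textbf{Step 4: the limit.} By \eqref{sandwich} and Step 2, $E^h(t)\to\{d\le a(t)\}$ in $L^1$ for all $t\in[0,3]$. For $t\in[2,3]$ the limit is $Q$. Up to an $\HH$-null set, $\bd^*Q$ is the smooth hypersurface $\bd Q\cap\{|x'|>1\}$. Its two sheets end on $\Sigma=\{|x'|=1,\ x_N=0\}$, both with outer conormal $-(x',0)$. Denoting its bounded classical mean curvature by $H_Q$, we get
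\[
\int_{\bd^*Q}\dive_\phi X\ud\HH=\int_{\bd^*Q}H_Q\,X\cdot\nu\ud\HH-2\int_\Sigma X\cdot(x',0)\ud\mathcal H^{N-2}.
\]
The last term is a nonzero measure, singular with respect to $\HH$. So \eqref{weakH} holds for no $H\in L^1(\bd^*Q)$.
\end{proof}

We close with two remarks on what is not proved here.

\begin{oss}
The family $U$ is obtained by a nonconstructive selection, and we make no claim of uniqueness.
\end{oss}

\begin{oss}
The forcing term in Theorem \ref{counter} satisfies the hypotheses of \cite[Theorem 1.2]{CDM}, but it is not Lipschitz. We do not know whether \eqref{energy} can fail for the uncorrected scheme when $f=0$ and $\phi=\psi=|\cdot|$.
\end{oss}

\end{document}
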